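\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ann}{Ann}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theor}{Theorem}

\begin{document}
\title{Wavefront sets of $p$-adic automorphic forms}
\author{Claude}
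\date{Autonomous unpublished manuscript}

\begin{abstract}
A mod $p$ or $p$-adic automorphic form on a definite unitary group generates a representation of $\GL_n$ at each split place away from $p$. We prove that the wavefront set of this representation does not depend on the place, provided that $p>2n$ is unramified and split. There is no hypothesis on the level, the weight or the Galois representation. This is an analogue for torsion classes of Clozel's conjecture on the invariance of the Arthur $\mathrm{SL}_2$. It gives a form of Ihara's lemma for every nilpotent orbit and every maximal ideal, Eisenstein or not. The proof restricts the form to a smaller unitary group and deforms the restriction in a Taylor--Wiles family, while the form itself stays fixed.
\end{abstract}
\maketitle

\section{Introduction}

Level raising theorems rest on Ihara's lemma. For a definite quaternion algebra $D$ over $\Q$ this comes down to the following consequence of strong approximation. Diamond and Taylor \cite{DT} applied it to forms mod $p$, and Newton \cite{Ne} applied it to $p$-adic forms to find intersections of old and new components of the eigencurve.

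\begin{theor}
If a continuous function on $D^\times\backslash(D\otimes\A_f)^\times$ is fixed by $\mathrm{SL}_2(\Q_l)$ for one prime $l$ at which $D$ splits, then the same is true for every such prime.
\end{theor}

In other words, the size of the representation which a form generates at $l$ is independent of $l$. For $\GL_2$ there are two possible sizes. For $\GL_n$ there is one for each partition of $n$, recorded by the wavefront set. The purpose of this paper is to show that the whole wavefront set is independent of the place, for mod $p$ and $p$-adic forms on definite unitary groups.

For a complex automorphic representation, the partition in question is the transpose of the one given by the Arthur $\mathrm{SL}_2$. Its independence of the place is then a case of a conjecture of Clozel \cite{Cl}, which for our groups follows from base change \cite{La} and the description of the discrete spectrum of $\GL_n$. That argument says nothing about a form mod $p$, whose local representations can be reducible and can be smaller than those of any lift, nor about a non-classical $p$-adic form.

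Earlier work on mod $p$ forms concerns the largest partition. Clozel, Harris and Taylor \cite[Conjecture B]{CHT} conjectured that at a non-Eisenstein maximal ideal every irreducible subrepresentation of the space of forms is generic. Cases of this have been obtained by Boyer \cite{Bo} and Yang \cite{Ya} from the geometry of Shimura varieties. We treat all partitions, so most of our theorem concerns the ideals which that conjecture excludes. For example, a form which has type $(n-2,2)$ at one place cannot have type $(n-1,1)$ at another.

We measure a form $f$ by restricting its translates to unitary subgroups $H$ in $m<n$ variables. At a split place $w$, a certain number $a_w$ of the $m$ Frobenius eigenvalues of these restrictions are free to move, and the others are tied to eigenvalues of $f$. The numbers $a_w$, for all $m$, determine the partition at $w$. Let $a$ be the largest value taken infinitely often by $a_w$ on a suitable Chebotarev set. A norm relation lets us deform one restriction in a Taylor--Wiles family, with $a$ directions at each auxiliary place. The Galois representation of this family is the sum of a constant part and a moving part of dimension $a$. A dimension count then shows that the moving part has no constant Frobenius eigenvalue at a given place $l$. This gives $a_l\ge a$, which is the harder inequality.

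Several of the tools are borrowed. The use of derivatives to study restriction goes back to \cite{BZ}; see also \cite{CS}. Our norm relation is a relative of those for diagonal cycles in \cite{LS}, and we prove it with the Brauer homomorphism of \cite{TV}. Patching with ultrafilters is due to Scholze \cite{Sc}.

\subsection{The main theorem}\label{statement}

Let $E$ be a totally imaginary quadratic extension of a totally real field $F\neq\Q$, with conjugation $c$. Let $G$ be the unitary group of a totally definite Hermitian space of dimension $n\ge2$. Throughout, \emph{$p>2n$ is a prime, unramified in $F$, such that all places of $F$ above $p$ split in $E$.} Put $k=\overline{\F}_p$, and from now on write $\A_f$ for the finite adeles of $F$.

A \emph{mod $p$ form} is a locally constant function $G(F)\backslash G(\A_f)\to k$. A \emph{$p$-adic form} is a continuous function $G(F)\backslash G(\A_f)\to\C_p$ fixed by a compact open subgroup of $G(\A_f^p)$. A \emph{split place} is a place $w\nmid p$ of $E$ with $w\ne w^c$. Such a place identifies a local factor of $G(\A_f)$ with $\GL_n(E_w)$, and we write $\pi_w(f)$ for the representation of this group generated by a form $f$.

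For a non-zero smooth representation $\pi$ of $\GL_n(E_w)$ and $1\le j\le n$, put
\[
\mu_j(\pi)=\max\{i_1+\dots+i_j:\ \pi^{(i_1,\dots,i_j)}\neq0\},
\]
where $\pi^{(i_1,\dots,i_j)}$ is the iterated Bernstein--Zelevinsky derivative and the $i_u$ are non-negative. If $\pi$ has finite length, let $\WF(\pi)$ be the set of partitions $\lambda$ of $n$ for which some irreducible constituent $\pi'$ satisfies $\mu_j(\pi')\ge\lambda_1+\dots+\lambda_j$ for all $j$.

To explain the definition, suppose that $\pi$ is irreducible. Then the differences $\lambda_j=\mu_j(\pi)-\mu_{j-1}(\pi)$, with $\mu_0=0$, form a partition. The space $\pi^{(\lambda_1,\dots,\lambda_n)}$ is non-zero, and is a line in characteristic $0$ (\cite[\S8]{Ze}, \cite[\S9]{MS}). Characters give $(1,\dots,1)$ and generic representations give $(n)$. Thus $\WF(\pi)$ is the usual wavefront set, and by \cite{HV} it governs the growth of the spaces of fixed vectors.

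\begin{theorem}\label{main}
Let $f$ be a non-zero mod $p$ or $p$-adic form on $G$. The integers $\mu_j(\pi_w(f))$ are independent of the split place $w$. If the $\pi_w(f)$ have finite length, which is automatic for mod $p$ forms, then $\WF(\pi_w(f))$ is independent of $w$.
\end{theorem}

The form need not be an eigenform, and it may be arbitrarily ramified at $w$ and at $p$. We make no claim about non-split places or places above $p$.

\section{Restricted automorphic forms and Ihara's lemma}

This section proves the first assertion of Theorem \ref{main} for mod $p$ forms. Since $\mu_n=n$, we fix $1\le j<n$ and put $m=n-j$. We write $\Gamma_K$ for the absolute Galois group of a field $K$ and $\epsilon$ for the $p$-adic cyclotomic character or its reduction. Frobenius elements are geometric.

\subsection{Derivatives and the Bernstein centre}\label{local}

Let $K/\Q_\ell$ be finite, with $\ell\neq p$, uniformiser $\varpi$ and residue field $\F_q$. Put $G_b=\GL_b(K)$ and $\nu=|\det|$, and embed $G_m$ in the upper left corner of $G_n$.

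By Helm and Moss \cite{HM}, for $g$ in the Weil group $W_K$ there is a monic polynomial $P_g(X)$ of degree $n$ with the following properties. Its coefficients lie in the centre of the category of smooth $W(k)[G_n]$-modules, and it acts on an irreducible $\pi$ of characteristic $0$ as the characteristic polynomial of $g$ on $\mathrm{rec}(\pi\otimes\nu^{(1-n)/2})$. We write $P'_g$ for the corresponding polynomial for $G_m$.

Every smooth module is a quotient of a $p$-torsion free one, so the next three facts follow from Bernstein's theory in characteristic $0$.
\begin{itemize}
\item Apart from the normalising twists, these polynomials are multiplicative under parabolic induction and Jacquet functors.
\item The coefficients of all the $P_g$, for $g$ in the inertia group $I_K$, generate an algebra which acts locally finitely.
\item On unramified vectors, $P_g=(X-1)^n$ for $g\in I_K$, and $P_{\Frob}=\sum_i(-1)^iq^{i(i-1)/2}T_iX^{n-i}$, where the $T_i$ are the usual Hecke operators.
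\end{itemize}

\begin{lemma}\label{restrict}
Let $\pi\neq0$ be a smooth representation of $G_n$ over $k$ or $\C_p$, and put $a=\mu_j(\pi)-j$.
\begin{enumerate}
\item Suppose that $P_g$ acts on $\pi$ by a polynomial with scalar coefficients. Multiply its roots by $\epsilon(g)^j$ to obtain a polynomial $\tilde P$. For $a\le b\le m$, let $\mathfrak b$ be the ideal of the closed set of monic polynomials of degree $m$ which share a factor of degree $m-b$ with $\tilde P$. There is an integer $C$, depending only on $n$ and $\tilde P$, such that $x(P'_g)$ kills $\pi$ for all $x\in\mathfrak b^C$.
\item Suppose that $a\ge1$, and let $r:W_K\to\GL_a(\overline{\Z}_p)$ have finite image and be irreducible over $\overline{\Q}_p$. Then $\pi$ contains a common eigenvector for the $P'_g$, $g\in I_K$, with eigenvalues of the form $\det(X-r(g))Q_g(X)$. If $\pi$ is generated by unramified vectors then $Q_g=(X-1)^{m-a}$.
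\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf W_b$ be the representation of $G_b$ compactly induced from a generic character of the maximal unipotent subgroup. We use three facts from \cite[\S\S3--4]{BZ}, which hold over $k$ by \cite[III.1]{Vi}. Derivatives are exact. The restriction of $\pi$ to $G_{n-1}$ has a filtration with pieces $\nu^{1/2}\pi^{(i)}\times\mathbf W_{i-1}$, for $1\le i\le n$. Finally, $(A\times B)^{(i)}$ has a filtration with pieces $A^{(i')}\times B^{(i-i')}$.

Applying these $j$ times gives a filtration of $\pi|_{G_m}$, of length bounded in terms of $n$, with pieces
\[
\nu^{j/2}\pi^{(i_1,\dots,i_j)}\times B .
\]
In a non-zero piece the first factor is a representation of $G_d$, with $d\ge n-\mu_j(\pi)=m-a$. The derivative is a quotient of a Jacquet module of $\pi$. On this piece, therefore, $P'_g=P_1P_2$, where $P_1$ is monic of degree $d$ and divides $\tilde P$. The universal ring carrying such a pair $(P_1,P_2)$ is Noetherian and depends only on $d$, $m$ and $\tilde P$. The ideal $\mathfrak b$ maps into its nilradical. This proves (1).

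For (2), choose $(i_1,\dots,i_j)$ with sum $a+j$ and non-zero derivative, placing any zero entries at the end. Then $i_1+\dots+i_u\ge u$ for all $u\le j$. At each step of the construction above take the top derivative of the factor $\mathbf W_b$, which is non-zero. This exhibits $\nu^{j/2}\pi^{(i_1,\dots,i_j)}\times\mathbf W_a$ as a subquotient of $\pi|_{G_m}$.

The supercuspidal representation attached to $r$ is a quotient of $\mathbf W_a$. So is its reduction mod $p$, which is irreducible and cuspidal \cite[III.1.1]{Vi}. Replacing the first factor by an irreducible subquotient, we get a subquotient of $\pi|_{G_m}$ on which the $P'_g$, $g\in I_K$, have the stated eigenvalues. Local finiteness gives an eigenvector in $\pi$.
\end{proof}

\subsection{A norm relation}\label{normsec}

Suppose now that $q\equiv1\bmod p$. Fix $1\le a\le m$ and a quotient $\Delta$ of $\F_q^\times$ of $p$-power order. Let $I\subset G_m$ be the standard Iwahori subgroup, and let $J_0\supset I$ be the parahoric subgroup with blocks $(1,\dots,1,m-a)$. The first $a$ diagonal entries define a map $J_0\to\Delta^a$. Call its kernel $J_1$, and put $I_1=I\cap J_1$.

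Since $q\equiv1$, the double cosets of $I$ identify the Hecke algebra $\F_p[I\backslash G_m/I]$ with the group algebra $\F_p[\Z^m\rtimes S_m]$. Let $e_u$ be the diagonal matrix with $\varpi$ in position $u$ and $1$ elsewhere, and put $X_u=[Ie_uI]$.

\begin{lemma}\label{norm}
There is an element $\xi\in\F_p[G_n]$ with the following property. Let $\phi$ be an unramified vector in a smooth $k$-representation of $G_n$, on which $P_{\Frob}=(X-1)^n$. Then $\xi\phi$ is fixed by $J_1$, and
\[
\sum_{\delta\in J_0/J_1}\delta\,\xi\phi=\prod_{u=1}^a(X_u-1)^n\phi .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the set of lattices in $K^n$, with standard lattice $y_0$. Put $P(X)=\sum(-1)^iT_iX^{n-i}$ and
\[
v=\prod_{u\le a}P(X_u)\,y_0\in\F_p[Y]^I .
\]
It is enough to show that $v$ is a trace from $J_1$ to $J_0$. The trace from $I$ to $J_0$ is the sum of the elements of $S_{m-a}$. These commute with $X_1,\dots,X_a$ and fix $y_0$, so this trace multiplies $v$ by the unit $(m-a)!$. It therefore suffices to show that $v$ is a trace from $I_1$ to $I$.

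The sum over an $I$-orbit is such a trace if its stabilisers lie in $I_1$. Any other orbit contains a point fixed by a diagonal matrix $\sigma\in I$ of $p$-power order, with $\sigma_u\ne1$ for some $u\le a$. We must show that $v$ vanishes on the fixed set $Y^\sigma$.

Write $K^n=\bigoplus V_\zeta$ for the eigenspace decomposition of $\sigma$. Then $Y^\sigma$ is the product of the sets of lattices in the $V_\zeta$. When we evaluate a Hecke operator applied to an $I$-invariant function at a point of $Y^\sigma$, the non-trivial $\sigma$-orbits in the defining sum contribute zero mod $p$. Hence restriction to $Y^\sigma$ carries $P(X)$ to $\prod_\zeta P_\zeta(X)$, where $P_\zeta$ is the Hecke polynomial of $\GL(V_\zeta)$. It also carries each $X_{u'}$ to the operator of the same name for the centraliser of $\sigma$ in $G_m$. Indeed, $Ie_{u'}I/I$ is a product of affine root groups, and its fixed points come from the roots which are trivial on $\sigma$.

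Take $\zeta=\sigma_u$. As $\zeta\ne1$ we have $V_\zeta\subset K^m$, so $\GL(V_\zeta)$ is a factor of the centralisers of $\sigma$ in both $G_m$ and $G_n$. For this factor, splitting $T_iy_0$ into Iwahori orbits expresses it as the $i$th elementary symmetric function of the $X_{u'}$ with $\sigma_{u'}=\zeta$, applied to $y_0$. Thus
\[
P_\zeta(X_u)\,y_0=\prod_{\sigma_{u'}=\zeta}(X_u-X_{u'})\,y_0=0 .
\]
All our operators commute, so $v$ vanishes on $Y^\sigma$.
\end{proof}

\subsection{Crystalline families in characteristic $p$}

In this subsection $K/\Q_p$ is finite and unramified. Fix an interval of integers. Call a finite $\F_p[\Gamma_K]$-module \emph{bounded} if it is a quotient of a lattice in a crystalline representation with Hodge--Tate weights in this interval.

\begin{lemma}\label{crys}
Let $A$ be a complete Noetherian local domain of characteristic $p$, with finite residue field $\F$. Let $a<p$, and let $r:\Gamma_K\to\GL_a(A)$ be continuous, with $r\bmod\m_A^i$ bounded for all $i$. Then $\det r(I_K)$ is finite. Moreover, the image in $A$ of the universal lifting ring of the associated $\PGL_a$-valued representation has dimension at most
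\[
a^2-1+[K:\Q_p]\,a(a-1)/2 .
\]
\end{lemma}

\begin{proof}
By \cite{CL}, one upper ramification group acts trivially on all bounded modules. Local class field theory now gives the first assertion.

Let $R^\square$ be the universal lifting ring of $\bar r$ over $\F$, and let $\mathcal X$ be the Emerton--Gee stack of \'etale $(\varphi,\Gamma)$-modules of rank $a$. Its reduced substack has dimension $[K:\Q_p]a(a-1)/2$. The pullback of this substack to $\mathrm{Spf}\,R^\square$ is given by a quotient $R^{\rm alg}$ of dimension $a^2+[K:\Q_p]a(a-1)/2$ \cite[Theorem 1.2.1 and \S\S3.6, 6.3, 8.3]{EG}. We claim that $R^\square\to A$ factors through $R^{\rm alg}$. We may assume that $\dim A\geq1$. The primes of dimension one are then dense, so we may assume that $A=\F[[Y]]$.

After a cyclotomic twist, Berger's Wach modules \cite{Be} provide an integer $h$ such that the $(\varphi,\Gamma)$-module of every bounded module contains a \emph{good} lattice. By this we mean an $\F_p[[X]]$-lattice $\M$ which is stable under the residue field $\kappa$ of $K$, under $\varphi$ and under $\Gamma$, and for which $X^h$ kills $\M/\varphi^*\M$ and $\Gamma$ acts trivially on $\M/X\M$. Sums of good lattices are good, as are their images in quotient objects and their intersections with subobjects. Comparing determinants of $\varphi$ bounds the index of one good lattice in another. Hence there is a largest good lattice, it is functorial, and descending chains of good lattices stabilise.

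Let $D_i$ be the $(\varphi,\Gamma)$-module of $r\bmod Y^i$. Let $\M$ be the inverse limit of the largest good lattices in the $D_i$. By the chain condition, the image of $\M$ in each $D_i$ is a good lattice. By maximality, the kernel of $\M\to D_i$ is $Y^i\M$. So $\M$ is $Y$-adically complete and $Y$-torsion free, and $\M/Y\M$ is finite projective over $(\kappa\otimes\F)[[X]]$. It follows that $\M$ is finite projective over $(\kappa\otimes A)[[X]]$. Also $X^h$ kills $\M/\varphi^*\M$, and $\Gamma$ acts trivially mod $X$, hence $X$-adically continuously. Thus $\M[1/X]$ defines a map $\mathrm{Spec}\,A\to\mathcal X$. This map factors through the reduced substack because $A$ is reduced, and the claim follows.

Let $A_0\subset A$ be the image in the statement. Apply the claim to the twist of $r$, over $A[[Z]]$, by the unramified character taking $\Frob$ to $1+Z$. This twist still has bounded reductions. Since $p\nmid a$, a lifting amounts to a projective lifting together with a lifting of the determinant. By the first assertion the determinant is constant on inertia, as $1+\m_A$ is torsion free. So the image of $R^\square$ in $A[[Z]]$ is a power series ring in one variable over $A_0$. Hence $\dim A_0+1\le\dim R^{\rm alg}$.
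\end{proof}

\subsection{Automorphic forms and Galois representations}\label{forms}

Fix an orthogonal basis of our Hermitian space, and let $H\subset G$ be the unitary group of the span of the first $m$ vectors. At a split place the inclusion $H\subset G$ is the one in section \ref{local}. Write $\mathcal A(G)$ and $\mathcal A(H)$ for the spaces of mod $p$ forms. The polynomials $P_g$ and $P'_g$, for all split $w$ and all $g\in W_{E_w}$, act on $\mathcal A(G)$. Restriction $\mathcal A(G)\to\mathcal A(H)$ commutes with the $P'_g$.

Let $U_p=\prod_{v|p}\GL_m(\OO_{F_v})\subset H(F\otimes\Q_p)$. Let $L$ be a $U_p$-stable lattice in an irreducible algebraic representation of this group, over $\OO=W(\F)$ for a large finite field $\F$. For a level $U=U^pU_p$, put
\[
S(U,L)=\{\psi:H(F)\backslash H(\A_f)\to L\ :\ \psi(hu)=u_p^{-1}\psi(h)\text{ for }u\in U\}.
\]
We always take $U$ to be a product of local groups, small enough to act freely on $H(F)\backslash H(\A_f)$. Then $S(U,L)\otimes k=\Hom_{U_p}(L^\vee,\mathcal A(H)^{U^p})$.

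Each automorphic representation contributing to $S(U,L)$ has a Galois representation $\rho:\Gamma_E\to\GL_m(\overline{\Q}_p)$ with the following properties (\cite{La}, \cite[\S2]{Gu}).
\begin{itemize}
\item $\rho^c\cong\rho^\vee\otimes\epsilon^{1-m}$.
\item $\rho$ is unramified over the places prime to $p$ at which $U$ is hyperspecial.
\item $\rho$ is crystalline above $p$, with Hodge--Tate weights determined by $L$.
\item $P'_g$ acts as $\det(X-\rho(g))$, for all split $w$ and all $g\in W_{E_w}$.
\end{itemize}
In particular, a system of eigenvalues $\n$ of the $P'_g$ on $S(U,L)\otimes k$ has a semisimple mod $p$ representation $\bar\rho_\n$. Every irreducible smooth $k$-representation of $U_p$ is a quotient of some $L^\vee\otimes k$, so this applies to all systems of eigenvalues in $\mathcal A(H)$. The same remarks apply to $G$.

\subsection{Restricted forms}\label{restricted}

Fix a non-zero $f\in\mathcal A(G)$ and let $\mathcal V$ be the span of its $G(\A_f)$-translates. At a split place $w$, the space $\mathcal V$ is a sum of copies of $\pi_w(f)$, so the two have the same $\mu_j$. Put
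\[
a_w=\mu_j(\pi_w(f))-j .
\]
The coefficients of the $P_g$ commute with $G(\A_f)$ and preserve a finite dimensional space containing $f$. So they generate a finite dimensional algebra of endomorphisms of $\mathcal V$. Choose a finite Galois extension $E_0/F$ which contains $E(\zeta_p,\zeta_{n!})$, and over which the Galois representations of its finitely many systems of eigenvalues become trivial.

Let $\mathcal P$ be the set of split places lying over places of $F$ which split completely in $E_0$. For $w\in\mathcal P$ we have $q_w\equiv1\bmod p$, and $P_{\Frob_w}=(X-1)^n$ on every common eigenvector of the $P_g$ in $\mathcal V$. Let $a$ be the largest integer which equals $a_w$ for infinitely many $w\in\mathcal P$. We will show that $a_l=a$ for every split place $l$.

\begin{lemma}\label{base}
Let $t$ be a split place with $a_t\ge1$, and let $r_t$ be a representation of $W_{E_t}$ of dimension $a_t$ as in Lemma \ref{restrict}(2). There are $U$, $L$ and an element $\phi\in\Hom_{U_p}(L^\vee,\mathcal V^{U^p})$ with the following properties.
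\begin{enumerate}
\item $\phi$ is an eigenvector for all the $P_g$.
\item The restriction $\psi\in S(U,L)\otimes k$ of $\phi$ has a non-zero component $\psi_\n$ in the generalised eigenspace of some system of eigenvalues $\n$.
\item For $g\in I_{E_t}$ we have $\det(X-\bar\rho_\n(g))=\det(X-\bar r_t(g))Q_g(X)$. If $f$ is unramified at $t$ then $Q_g=(X-1)^{m-a_t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{restrict}(2) gives a non-zero eigenspace in $\mathcal V$ for the $P'_g$, $g\in I_{E_t}$. Inside it choose a non-zero common eigenspace $\mathcal V'$ for the $P_g$. This is stable under the factors of $G(\A_f)$ away from $t$. It contains an irreducible representation of $U_p$, so there is a non-zero $\phi\in\Hom_{U_p}(L^\vee,\mathcal V')$ for some $L$. By weak approximation, $G(F)$ is dense in the product of the local groups at $t$ and above $p$. So after translating $\phi$ away from $t$ and $p$, we may assume that it does not vanish at the identity. Now choose $U^p$ fixing $\phi$, and any $\n$ with $\psi_\n\ne0$.
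\end{proof}

\begin{proposition}\label{upper}
We have $a_l\le a$ for every split place $l$.
\end{proposition}

\begin{proof}
We may assume that $a_l\ge1$. Take an irreducible representation of $W_{E_l}$ of dimension $a_l$ with finite image. After a sufficiently ramified twist, some $g\in I_{E_l}\cap\Gamma_{E_0}$ acts on it by a non-trivial scalar of order prime to $p$. Lemma \ref{base}, with $t=l$, gives $\phi$ and $\n$ such that at least $a_l$ eigenvalues of $\bar\rho_\n(g)$ differ from $1$. By the Chebotarev density theorem, the same holds for $\bar\rho_\n(\Frob_w)$ for infinitely many $w\in\mathcal P$.

On the other hand, apply Lemma \ref{restrict}(1) at $w$ to the representation generated by the values of $\phi$. It shows that at least $m-a_w$ eigenvalues of $\bar\rho_\n(\Frob_w)$ equal $1$. So $a_w\ge a_l$ for infinitely many $w\in\mathcal P$.
\end{proof}

\subsection{A family of restricted forms}\label{family}

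It remains to prove that $a_l\ge a$, and we may assume that $a\ge1$. Fix $l$. Choose $t\in\mathcal P$, different from $l$ and $l^c$ and of residue characteristic $\ell>n$, such that $a_t=a$ and $f$ is unramified at $t$. Call an element of $\GL_a(k)$ \emph{regular} if its eigenvalues are distinct and none of them equals $1$. We choose $r_t$, with image of order prime to $p$, so that
\begin{equation}\label{span}
\text{the regular elements of $\bar r_t(I_{E_t})$ span $M_a(k)$.}
\end{equation}

To do this, let $K'/E_t$ be a totally ramified cyclic extension of degree $a$, with group $C_a$. It exists because $\zeta_{n!}\in E_0$. The principal units of $K'$ modulo torsion are free over $\Z_\ell[C_a]$, so they surject onto $(\Z/\ell^e)[C_a]$ for any $e$. Inducing a suitable character of $K'^\times$ of order $\ell^e$ gives a representation $r_t$ which maps both $W_{E_t}$ and $I_{E_t}$ onto the group of monomial matrices $\mu_{\ell^e}\wr C_a$. For $\gamma\in C_a$, the diagonal matrices $d$ such that $\gamma d$ is regular form a non-empty Zariski open set. So (\ref{span}) holds for large $e$.

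Let $\phi,\psi,U,L,\n$ be given by Lemma \ref{base}. Enlarge $\F$ so that it contains the values of $\phi$ and the eigenvalues of $\bar\rho_\n$, and so that all irreducible $k$-representations of $\Gal(E_0/E)$ are defined over it. Let $S$ be a finite set of finite places of $F$ containing those above $p$, those below $l$ and $t$, and those ramified in $E_0$. We take $S$ so large that outside it $U$ is hyperspecial, with $U_w=\GL_m(\OO_{E_w})$ and $\phi$ unramified at the split places.

An \emph{auxiliary place of level $N$} is a place $w\in\mathcal P$, not above $S$, such that $q_w\equiv1\bmod p^N$ and $\bar\rho_\n(\Frob_w)$ has eigenvalues $\beta_{w,1},\dots,\beta_{w,a},1,\dots,1$, with the $\beta_{w,u}$ distinct and different from $1$. Such places exist, by the Chebotarev density theorem applied to an element of $I_{E_t}$ with regular image.

Suppose given $s\ge1$ and, for each large $N$, an ordered set $Q_N$ of $s$ auxiliary places of level $N$ lying over distinct places of $F$. For each of them fix a surjection $\F_{q_w}^\times\to\Z/p^N$. Define $U_1(N)\subset U_0(N)\subset U$ by using the groups $J_1\subset J_0$ of section \ref{normsec} at the places of $Q_N$. Their quotient is $\Delta_N=(\Z/p^N)^{as}$. Put $\Lambda=\F[[\Z_p^{as}]]$, and write $\delta_{i,u}$, for $i\le s$ and $u\le a$, for the standard generators of $\Z_p^{as}$ and of $\Delta_N$.

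For $w\in Q_N$ and $u\le a$, let $Z_{w,u}$ be the double coset operator of $e_1\cdots e_u$. These operators commute with each other and with $\Delta_N$. They are given by the same formula at the levels $J_1$, $J_0$ and $I$. Let $M_N$ be the direct summand of $S(U_1(N),L)_\n$ on which every $Z_{w,u}$ has residual eigenvalue $\beta_{w,1}\cdots\beta_{w,u}$. Let $\T_N$ be the $\OO$-algebra of endomorphisms of $M_N$ generated by $\Delta_N$ and the coefficients of the $P'_g$.

The Galois representations of section \ref{forms} give a continuous $m$-dimensional pseudocharacter $\Theta_N:\Gamma_E\to\T_N$. As $p>m$, we may speak of its characteristic polynomials. The $J_1$-invariants of an admissible representation in characteristic $0$ inject into its Jacquet module for $G_1^a\times G_{m-a}$. So an element of inertia at the $i$th place of $Q_N$ which maps to $1\in\Z/p^N$ has characteristic polynomial
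\begin{equation}\label{inertia}
(X-1)^{m-a}\prod_{u\le a}(X-\delta_{i,u}).
\end{equation}

Fix a non-principal ultrafilter on the set of $N$. The words `most $N$' and `limit' will refer to it.

\begin{proposition}\label{patch}
There is a complete local domain $A\supset\Lambda$, finite over $\Lambda$ and with residue field $\F$, with the following property. For most $N$ there are surjections
\[
\T_N/\Ann(\psi_N)\longrightarrow A_N=A/\m_A^{i(N)},\qquad \lim i(N)=\infty,
\]
compatible with the $\delta_{i,u}$. Here $\psi_N\in M_N/p$ is the projection of the restriction of a linear combination of translates of $\phi$ at the places of $Q_N$.
\end{proposition}

\begin{proof}
The module $M_N$ is a summand of a free $\OO[\Delta_N]$-module, so it is free. Its rank is the $\OO$-rank of its $U_0(N)$-invariants. Let $\Pi$ contribute to these invariants, and let $w\in Q_N$. As $q_w\equiv1$, unramified characters with distinct reductions are not linked. So $\Pi_w=\chi_1\times\dots\times\chi_a\times\Pi_0$, where $\chi_u$ lifts $\beta_{w,u}$. By the geometric lemma, the part of $\Pi_w^{J_0}$ cut out by the $Z_{w,u}$ is the space of unramified vectors in $\Pi_0$. This has the same dimension as the space of unramified vectors in $\Pi_w$. Hence the rank of $M_N$ is at most the $\OO$-rank of $S(U,L)$.

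Apply Lemma \ref{norm} to $\phi$ at each place of $Q_N$, restrict to $H$ and project to $M_N/p$. This defines $\psi_N$. Its trace over $\Delta_N$ is the projection of $\prod_{w,u}(X_{w,u}-1)^n\psi_\n$. We claim that this projection is non-zero.

The vector $\psi_\n$ is fixed by $S_m^s$. This group permutes transitively the possible systems of generalised eigenvalues of the $X_{w,u}$, namely the orderings of the eigenvalues of the $\bar\rho_\n(\Frob_w)$. So $\psi_\n$ has a non-zero component for every ordering. Since $Z_{w,u}=X_{w,1}\cdots X_{w,u}$ mod $p$, our projection picks out the component where $X_{w,u}$ has eigenvalue $\beta_{w,u}$ for all $u\le a$. The operators $X_{w,u}-1$ are invertible on it, which proves the claim. It follows that $\psi_N\notin\m_\Lambda(M_N/p)$.

For most $N$ we may identify $M_N/p$ with $\F[\Delta_N]^h$, for a fixed $h$. The limit $\psi_\infty\in\Lambda^h$ of the $\psi_N$ is non-zero. The limits of sequences $x_N\in\T_N$ form a commutative local $\Lambda$-subalgebra $A'$ of $M_h(\Lambda)$. The ring $A'/\Ann(\psi_\infty)$ is finite and torsion free over $\Lambda$. Let $A$ be its quotient by a minimal prime.

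For each $i$, the rings $A'$ and $\T_N$ have the same image in the finite ring $M_h(\Lambda/\m_\Lambda^i)$ for most $N$. By the Artin--Rees lemma we obtain surjections $\T_N\to A/\m_A^i$ for most $N$. They kill $\Ann(\psi_N)$ for most $N$, because a limit of elements of these ideals kills $\psi_\infty$. Finally let $i=i(N)$ grow slowly enough.
\end{proof}

We will decrease the $i(N)$ when necessary, keeping their limit infinite.

\subsection{The constant part and the moving part}\label{moving}

Let $\Gamma^*_E$ be the ultrapower of $\Gamma_E$. It contains $\Gamma_E$ diagonally. It also contains the ultrapower $\Gamma^*_{E_0}$ of $\Gamma_{E_0}$ as a normal subgroup, with quotient $\Gal(E_0/E)$. The limit of the $\Theta_N$ is a pseudocharacter $\Theta:\Gamma^*_E\to A$.

\begin{proposition}\label{split}
There is a representation $\tau$ of $\Gal(E_0/E)$ over $\F$, of dimension $m-a$, such that $\Theta-\tr\tau$ is a pseudocharacter of dimension $a$. We have $\bar\rho_\n=\tau\oplus\bar r$, where $\bar r|_{I_{E_t}}\cong\bar r_t|_{I_{E_t}}$.
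\end{proposition}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of $A$, and let $\rho:\Gamma^*_E\to\GL_m(\Omega)$ be semisimple with trace $\Theta$ \cite{Ro}. Let $\mathcal G$ and $\mathcal G_0$ be the Zariski closures of the images of $\Gamma^*_E$ and $\Gamma^*_{E_0}$. They have the same identity component $\mathcal G^\circ$, which is reductive.

We have $a_w\le a$ for all but finitely many $w\in\mathcal P$. Apply Lemma \ref{restrict}(1) at these places, with $b=a$ and $\tilde P=(X-1)^n$. The ideal $\mathfrak b$ and the exponent $C$ do not depend on $w$ or $N$. The elements of $\mathfrak b^C$, evaluated at the characteristic polynomial of $\Frob_w$, kill $\psi_N$. By the Chebotarev density theorem the same holds for every element of $\Gamma_{E_0}$. Pass to the limit and use that $A$ is a domain. We find that every element of $\mathcal G_0$ has the eigenvalue $1$ with multiplicity at least $m-a$.

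Let $\mathcal T$ be a maximal torus of $\mathcal G^\circ$. We have just shown that at least $m-a$ of its weights on $\Omega^m$ are zero. By (\ref{inertia}), some element of $\mathcal G$ has $a$ multiplicatively independent eigenvalues, so $\mathcal T$ has $a$ linearly independent weights. Hence there are exactly $a$ non-zero weights, and they form a basis of the character group of $\mathcal T$.

Let $\eta$ be the cocharacter which pairs to $1$ with each of them. The normaliser of $\mathcal T$ in $\mathcal G$ permutes the weights, so it fixes $\eta$. In particular $\eta$ is fixed by the Weyl group, so it is central in $\mathcal G^\circ$. It is then central in $\mathcal G$, since the normaliser meets every component. Its weight spaces give a $\mathcal G$-stable decomposition $\Omega^m=V_0\oplus V_1$, with $\dim V_1=a$.

For $g\in\mathcal G_0$ and generic $z\in\Omega^\times$, the element $\eta(z)g$ has no eigenvalue $1$ on $V_1$. So $g$ is unipotent on $V_0$. The normal subgroup $\mathcal G_0$ acts semisimply, so it acts trivially on $V_0$. We take $\tau=V_0$. Reducing mod $\m_A$ gives $\bar\rho_\n=\tau\oplus\bar r$ with $\dim\bar r=a$. Since $I_{E_t}\subset\Gamma_{E_0}$, the last assertion follows from Lemma \ref{base}(3).
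\end{proof}

By (\ref{span}), $\bar r$ is absolutely irreducible. It is the only constituent of $\bar\rho_\n$ which is non-trivial on $\Gamma_{E_0}$. So $\bar r$ and $\tau$ do not depend on the choice of the $Q_N$, and each of them satisfies $\rho^c\cong\rho^\vee\otimes\epsilon^{1-m}$.

After decreasing $i(N)$, the image of $\Theta_N-\tr\tau$ in $A_N$ is a pseudocharacter of dimension $a$ for most $N$. By \cite{Ro} it is the trace of a lifting $r_N:\Gamma_E\to\GL_a(A_N)$ of $\bar r$. Let $r:\Gamma^*_E\to\GL_a(A)$ be the limit. Local Galois groups are topologically finitely generated. So $r$ is continuous on the decomposition groups at the places above $S$, and we may assume that it lifts $r_N$ on these groups.

At the places above $p$, the representation $r$ satisfies the hypothesis of Lemma \ref{crys}. To see this, let $B_N$ be the image of $\T_N[\Gamma_E]$ in the product of the matrix algebras of the Galois representations contributing to $M_N$. It is a lattice in a representation which is crystalline above $p$, with weights determined by $L$. Choose $g_0\in I_{E_t}$ with $\bar r(g_0)$ regular, so that $\tau(g_0-1)=0$ and $r_N(g_0-1)$ is invertible. If $x\in\T_N[\Gamma_E]$ maps to zero in $B_N$, then in $A_N$ we have
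\[
\tr r_N(x(g_0-1)y)=\Theta_N(x(g_0-1)y)=0\quad\text{for all }y\in\T_N[\Gamma_E].
\]
As $r_N$ maps $\T_N[\Gamma_E]$ onto $M_a(A_N)$, this forces $r_N(x)=0$. So $M_a(A_N)$, and hence $r_N$, is a quotient of $B_N$.

Finally, let $\Gal(E/F)$ act on $\PGL_a$ by the inverse transpose. Comparing traces gives $r_N^c\cong r_N^\vee\otimes\epsilon^{1-m}$. By Schur's lemma, the projectivisation of $r_N$ extends canonically to a homomorphism
\[
\varrho_N:\Gamma_F\to\PGL_a(A_N)\rtimes\Gal(E/F),
\]
which is unramified outside $S$ and $Q_N$. Let $\bar\varrho$ be its reduction. Through $\bar\varrho$ the group $\Gamma_F$ acts on $\g=\mathfrak{pgl}_a(\F)=\mathfrak{sl}_a(\F)$.

\subsection{Choosing the auxiliary places}

Choose $x\in E^\times$ generating a positive power of the prime $l$, and put $y=x/x^c$. Write $\Gamma_{F,S}$ for the Galois group of the maximal extension of $F$ unramified outside $S$ and infinity.

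\begin{lemma}\label{choose}
There are integers $s$ and $b$, and sets $Q_N$ as in section \ref{family} for all $N\ge b$, such that
\begin{enumerate}
\item $y$ is not a $p^b$th power modulo the first place of $Q_N$;
\item the map $H^1(\Gamma_{F,S},\g(1))\to\prod_{w\in Q_N}H^1(E_w,\g(1))$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_N$ be the extension of $E_0(\zeta_{p^N})$ cut out by $\bar r$. Suppose that $g_0\in I_{E_t}$ has regular image and that $g_1\in\Gamma_{E_N}$. By the Chebotarev density theorem, there are infinitely many auxiliary places of level $N$ whose Frobenius is as close as we like to $g_1g_0$.

The ramification index of $l$ in $E_N$ does not depend on $N$, and $y$ has non-zero valuation at $l$. So for some $b$ the element $y$ is not a $p^b$th power in any $E_N$. Choose $g_1$ moving a $p^b$th root of $y$. The element $g_0$ fixes this root, so we obtain a place as in (1).

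For (2) we take $s=1+\dim H^1(\Gamma_{F,S},\g(1))$. It is enough to find, for each non-zero class $[z]$, an auxiliary place at which it is non-zero.

We first check that $z$ is non-zero on $\Gamma_{E_N}$. The degree of $E(\zeta_p)/F$ is prime to $p$, so it suffices to show that $H^1(\Gal(E_N/E(\zeta_p)),\g)=0$. The group $\bar r(\Gamma_{E(\zeta_p)})$ is absolutely irreducible and $p\ge2(a+1)$, so its first cohomology with coefficients in $\g$ vanishes by \cite{GHTT}. The kernel of $\bar r$ on $\Gal(E_N/E(\zeta_p))$ embeds in $\Gal(E_0(\zeta_{p^N})/E)$, where $I_{E_t}$ has trivial image. So $I_{E_t}$ centralises this kernel. As $\g^{I_{E_t}}=0$, the kernel has no non-zero equivariant homomorphism to $\g$. Inflation--restriction gives the required vanishing.

Now choose $g_1$ with $z(g_1)\neq0$. By (\ref{span}) we can choose $g_0$ with regular image and $\tr(\bar r(g_0)z(g_1))\ne0$. Then $z(g_1)\notin(g_0-1)\g$. Since $z(g_1g_0)=z(g_1)+z(g_0)$, one of $g=g_0$ and $g=g_1g_0$ satisfies $z(g)\notin(g-1)\g$. An auxiliary place with Frobenius close to $g$ has the required property.
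\end{proof}

\subsection{A dimension count}

\begin{proposition}\label{count}
If the $Q_N$ are chosen as in Lemma \ref{choose}, then no eigenvalue of $r(\Frob_l)$ is algebraic over $\F_p$.
\end{proposition}

\begin{proof}
Put $d=(a^2-1)|S|$ and $e=[F:\Q]\,a(a-1)/2$. Let $R_N$ be the universal deformation ring over $\F$ of $\bar\varrho$, for deformations unramified outside $S$ and $Q_N$. It exists because $H^0(F,\g)=0$. Adding framings at the places of $S$ gives the ring $R_N[[y_1,\dots,y_d]]$. This is an algebra over the completed tensor product $R^{\rm loc}$ of the universal lifting rings $R_v$ of $\bar\varrho|_{\Gamma_{F_v}}$, for $v\in S$.

The dual Selmer group vanishes by Lemma \ref{choose}(2). So the Greenberg--Wiles formula, as in \cite[\S3.2]{Ki}, shows that the number of generators of this algebra over $R^{\rm loc}$ is at most
\[
\sum_{w\in Q_N}h^0(E_w,\g(1))-\sum_{v|\infty}h^0(F_v,\g)\ \le\ (a-1)s-e .
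\]
Here we used that $\bar r(\Frob_w)$ has distinct eigenvalues, and that a complex conjugation fixes an orthogonal or symplectic Lie subalgebra of $\g$. Put $g=(a-1)s-e$. Taking the limit of the maps
\[
R^{\rm loc}[[x_1,\dots,x_g]]\twoheadrightarrow R_N[[y_1,\dots,y_d]]\longrightarrow A_N[[y_1,\dots,y_d]]
\]
defined by $\varrho_N$, we obtain a local homomorphism $R^{\rm loc}[[x_1,\dots,x_g]]\to A[[y_1,\dots,y_d]]$.

For $v\nmid p$, the ring $R_v$ has dimension $a^2-1$. This is because the scheme of Langlands parameters is flat, of relative dimension equal to that of the dual group \cite[Theorem 4.1]{DHKM}. For $v|p$, the map from $R_v$ classifies a conjugate of the projectivisation of $r$, so Lemma \ref{crys} bounds the dimension of its image. Altogether, the image of our homomorphism has dimension at most $d+e+g=d+(a-1)s$. The target has dimension $d+as$. So the closed fibre has dimension at least $s$.

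Modulo any power of the maximal ideal, our image agrees with that of $R_N[[y_1,\dots,y_d]]$ for most $N$. Thus the closed fibre is a quotient of $A$ over which the projective deformation is trivial. Choose a domain $\bar A$ of dimension at least $s$ which is a quotient of it. Over $\bar A$ the representation $r$ has the characteristic polynomials of $\chi\otimes\bar r$, where
\[
\chi=(\det r/\det\bar r)^{1/a}:\Gamma^*_E\to1+\m_{\bar A}.
\]
By (\ref{inertia}), the elements $\delta_{i,1},\dots,\delta_{i,a}$ have a common image $\delta_i$ in $\bar A$. It is the value of $\chi$ on the corresponding element of inertia. Since $\bar A$ is finite over $\Lambda$ and has dimension at least $s$, the $\delta_i$ define an embedding $\F[[\Z_p^s]]\subset\bar A$.

Suppose that $r(\Frob_l)$ has an eigenvalue algebraic over $\F_p$. Then $\det(r(\Frob_l)^M-1)=0$ for some $M\geq1$, so $\chi(\Frob_l)$ is a root of unity. The group $1+\m_{\bar A}$ is torsion free, so $\chi(\Frob_l)=1$. For the same reason $\chi$ is unramified above $S$. Indeed, it has finite image on inertia, by local class field theory away from $p$ and by Lemma \ref{crys} above $p$.

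Let $\chi_N$ be the character of $\Gamma_E$ obtained in the same way from $r_N$, with values in $\bar A/\m_{\bar A}^{i(N)}$. It satisfies $\chi_N^c=\chi_N^{-1}$, it is unramified outside $Q_N\cup Q_N^c$, and it is trivial at $l$. The reciprocity law applied to $x$ gives
\[
\prod_{w\in Q_N}\chi_{N,w}(y)=1 .
\]
In the limit this becomes $\prod_i\delta_i^{c_i}=1$, where $c_i\in\Z_p$ is the limit of the images of $y$ in $\Z/p^N$ at the $i$th place of $Q_N$. By Lemma \ref{choose}(1) we have $c_1\neq0$. This contradicts the embedding $\F[[\Z_p^s]]\subset\bar A$.
\end{proof}

\begin{theorem}\label{modp}
For a non-zero mod $p$ form $f$, the integer $\mu_j(\pi_w(f))$ is independent of the split place $w$.
\end{theorem}

\begin{proof}
By Proposition \ref{upper} it remains to show that $a_l\ge a$ when $a\geq1$. Apply Lemma \ref{restrict}(1) at $l$, with $g=\Frob_l$ and $b=a_l$. The resulting elements of $\T_N$ kill $\psi_N$. So at least $m-a_l$ eigenvalues of $(\tau\oplus r)(\Frob_l)$ lie in $k$. By Proposition \ref{count}, exactly $m-a$ of them do.
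\end{proof}

\section{Applications}

We now complete the proof of Theorem \ref{main} and draw some consequences.

\subsection{Wavefront sets and $p$-adic forms}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to compare split places $t$ and $l$ lying over distinct places of $F$.

Let $f$ be a $p$-adic form and put $a=\mu_j(\pi_t(f))-j$. We show that $\mu_j(\pi_l(f))\ge a+j$, and may assume that $a\ge1$. For $g$ in an open subgroup of $I_{E_t}$ we have $P_g=(X-1)^n$ on $\pi_t(f)$. As in Proposition \ref{upper}, choose such a $g$ and an irreducible $r$ of dimension $a$ with finite image, such that $r(g)$ is a scalar $\zeta\ne1$ of order prime to $p$. Lemma \ref{restrict}(2) gives an eigenvector $f'\in\pi_t(f)$ for $P'_g$, with eigenvalue divisible by $(X-\zeta)^a$. Scale $f'$ to have supremum norm $1$, and let $\bar f'\neq0$ be its reduction.

By Lemma \ref{restrict}(1) we have $\mu_j(\pi_t(\bar f'))\ge a+j$. Theorem \ref{modp} gives the same inequality at $l$. As a $W(k)[\GL_n(E_l)]$-module, $\pi_l(\bar f')$ is a subquotient of $\pi_l(f')$, which is a quotient of $\pi_l(f)$. Since derivatives are exact, $\mu_j(\pi_l(f))\ge a+j$. By symmetry this proves the first assertion.

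For a mod $p$ form, $\pi_w(f)$ is admissible and finitely generated, so it has finite length \cite[II.5.10]{Vi}. Now let $f$ be any form for which these representations have finite length, and let $\pi'$ be a constituent of $\pi_t(f)$. Choose a subrepresentation of $\pi_t(f)$ which is minimal among those having $\pi'$ as a constituent. It has a unique maximal proper subrepresentation, with quotient $\pi'$. So it equals $\pi_t(f')$ for some $f'$.

Choose $f''\in\pi_l(f')$ generating an irreducible representation $\pi''$ at $l$. Then $\pi''$ is a constituent of $\pi_l(f)$. Also $\pi_t(f'')$ is a non-zero quotient of $\pi_t(f')$, so it has $\pi'$ as a constituent. Therefore
\[
\mu_j(\pi'')=\mu_j(\pi_t(f''))\ge\mu_j(\pi')\quad\text{for all }j .
\]
Thus $\WF(\pi_t(f))\subset\WF(\pi_l(f))$, and we conclude by symmetry.
\end{proof}

\subsection{Ihara's lemma at an arbitrary maximal ideal}

Let $l$ be a split place and $U^l$ a level away from $l$. Let $\m$ be a maximal ideal of the Hecke algebra acting on $\mathcal A(G)^{U^l}$, with Galois representation $\bar\rho_\m$. Let $t$ be a split place at which $U^l$ contains $\GL_n(\OO_{E_t})$.

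\begin{corollary}\label{ihara}
Suppose that the partition $\lambda$ lies in the wavefront set of every irreducible $k$-representation of $\GL_n(E_t)$ having a non-zero unramified vector with Hecke polynomial $\det(X-\bar\rho_\m(\Frob_t))$. Then $\lambda$ lies in the wavefront set of every irreducible $\GL_n(E_l)$-subrepresentation of $\mathcal A(G)^{U^l}_\m$.
\end{corollary}

\begin{proof}
Let $f$ generate such a subrepresentation. The hypothesis applies to any irreducible quotient of $\pi_t(f)$. So $\lambda\in\WF(\pi_t(f))=\WF(\pi_l(f))$.
\end{proof}

Thus one Frobenius element bounds the degeneracy of the subrepresentations at every split place. If no two of its eigenvalues have ratio $q_t$, the principal series at $t$ is irreducible and we may take $\lambda=(n)$. This is the conclusion predicted in \cite{CHT}.

In the other direction, a degenerate form has an Eisenstein property which reflects its degree of degeneracy.

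\begin{theorem}\label{eis}
Let $f$ be a mod $p$ eigenform for all the $P_g$, with Galois representation $\bar\rho$, and let $\mu_j$ be the common value of the $\mu_j(\pi_w(f))$. For $1\le j<n$ there is a representation $\tau$ of $\Gamma_E$ of dimension $n-\mu_j$ such that, for every $g\in\Gamma_E$, the characteristic polynomials of $\tau(g)$ and of $\epsilon(g)^{-j}\tau(g)$ each divide that of $\bar\rho(g)$.
\end{theorem}

\begin{proof}
If $a\ge1$, take $\tau$ from Proposition \ref{split}. It depends only on $\n$, so the same $\tau$ serves for all split $l\ne t,t^c$. Since $a_l=a$, Lemma \ref{restrict}(1) shows that the characteristic polynomials of $\Frob_l$ on $\tau\oplus r$ and on $\bar\rho\otimes\epsilon^j$ share a factor of degree $m-a$. By Proposition \ref{count} this factor is $\det(X-\tau(\Frob_l))$. If $a=0$, take $\tau=\bar\rho_\n$ for any $\n$ occurring in the restriction of $\mathcal V$ to $H$. Lemma \ref{restrict}(1) then gives the same divisibility.

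The Chebotarev density theorem now proves the assertion for $\epsilon^{-j}\tau$. The assertion for $\tau$ follows from $\tau^c\cong\tau^\vee\otimes\epsilon^{1-m}$ and $\bar\rho^c\cong\bar\rho^\vee\otimes\epsilon^{1-n}$.
\end{proof}

Arthur's conjectures suggest that $\tau$ is a summand of $\bar\rho$. Our argument compares only characteristic polynomials, and we have not proved this.

\subsection{Lattices in non-tempered representations}

Let $f$ be a $p$-adic form with values in a finite extension of $\Q_p$. Let $t$ and $l$ be split places over distinct places of $F$, and suppose that $\pi_t(f)$ and $\pi_l(f)$ are irreducible. The forms with integral values give a lattice $\mathcal L\subset\pi_l(f)$. The next result identifies this lattice locally, whether or not $\pi_l(f)$ is generic. It applies, for instance, to Speh representations.

\begin{corollary}
Suppose that the reduction of $\pi_t(f)$ mod $p$ is irreducible. Then the socle of $\mathcal L\otimes k$ is the unique constituent of the reduction of $\pi_l(f)$ which has the same wavefront set as $\pi_l(f)$. This property determines $\mathcal L$ up to scaling.
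\end{corollary}

\begin{proof}
Derivatives commute with reduction mod $p$ \cite[III.1]{Vi}. Let $f'\in\mathcal L$ have non-zero reduction $\bar f'$. Then $\pi_t(\bar f')$ is a non-zero subrepresentation of a reduction of $\pi_t(f')\cong\pi_t(f)$, so it is the whole reduction. Two applications of Theorem \ref{main} give
\[
\mu_j(\pi_l(\bar f'))=\mu_j(\pi_t(\bar f'))=\mu_j(\pi_t(f))=\mu_j(\pi_l(f)).
\]
So every irreducible subrepresentation of $\mathcal L\otimes k$ has the same partition $\lambda$ as $\pi_l(f)$. Since $\pi_l(f)^{(\lambda_1,\dots,\lambda_n)}$ is a line, only one constituent has this partition, and it occurs once. This identifies the socle.

Let $\mathcal L'$ be another lattice with the same socle, scaled so that it lies in $\mathcal L$ and the map $\mathcal L'\otimes k\to\mathcal L\otimes k$ is non-zero. The image contains the socle. A non-zero kernel would contain a second copy of that constituent, which is impossible. So the map is injective. It is then bijective, as both sides have the same length, and $\mathcal L'=\mathcal L$.
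\end{proof}

\end{document}
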